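# Analytic linearization in several variables: an exact small-divisor criterion outside codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For which matrices $A$ is every formally linearizable holomorphic vector field $Az+O(|z|^2)$ holomorphically linearizable? For nonresonant $A$, an exact arithmetic criterion was known only in dimension two, where it is Bruno's condition. We replace Bruno's sum by a recursion of linear programs that records the directions of the small divisors as well as their sizes. In every dimension, the resulting condition is sufficient, and it is necessary along every sparse sequence of divisors. It is necessary and sufficient outside a set of eigenvalues of codimension two, and in particular whenever all eigenvalues but one form a Diophantine vector. The same results hold for germs of maps. As a consequence, Bruno's condition is not necessary for vector fields in $\mathbb C^3$ or for maps of $\mathbb C^2$.

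## 1. Introduction

### 1.1 The problem and previous results

Call a complex $n\times n$ matrix $A$ **rigid** if every germ of holomorphic vector field $Az+O(|z|^2)$ that is formally linearizable is holomorphically linearizable. Gong [G, Cor. 2.3] proved that the nilpotent $2\times2$ Jordan block is rigid. Stolovitch and Verstringe [SV] proved a convergence theorem for nilpotent linear parts in higher dimension. Small divisors do not arise in these cases, and they are the main difficulty in deciding which matrices are rigid.

Let $\lambda=(\lambda_1,\dots,\lambda_d)$ be the distinct eigenvalues of $A$. For real vectors, $|\cdot|$ is the $\ell^1$ norm, $\le$ is the componentwise order, and $p^+$ is the positive part. Put
$$P=\{\alpha-e_j:\ \alpha\in\mathbb N^d,\ |\alpha|\ge2,\ 1\le j\le d\},\qquad N(p)=|p^+|,\qquad \delta(p)=\langle p,\lambda\rangle .$$
The matrix is **nonresonant** if $\delta$ does not vanish on $P$. Formal linearizability is then automatic, and we set
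$$w_\lambda(p)=\log^+\frac1{|\delta(p)|},\qquad \Omega_k=\max_{N(p)<2^{k+1}}w_\lambda(p).$$

For diagonalizable nonresonant $A$, the following results were known.

* Bruno [B], extending Siegel [S], proved that $\sum 2^{-k}\Omega_k<\infty$ is sufficient for rigidity.
* The Cremer-type condition $\sup 2^{-k}\Omega_k<\infty$ is necessary [B].
* Bruno's condition is necessary for maps of $\mathbb C$ (Yoccoz [Y]) and for vector fields in $\mathbb C^2$ (Pérez-Marco and Yoccoz [PY]).

In higher dimension the gap between the two conditions has remained open; see [F, §3.4], and [C] for the analogous problem on tori. Argentieri and Corsi [AC] found a direction-dependent sufficient condition, weaker than Bruno's, for diffeomorphisms of the torus. They suggested that a similar statement should hold for germs. I know of no earlier general necessary condition in higher dimension that detects the accumulation of small divisors.

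### 1.2 The criterion

Given $w:P\to[0,\infty)$, define recursively
$$B_w(p)=w(p)+\max\Big\{\sum_s t_sB_w(s):\ t_s\ge0,\ \sum_s t_ss^+\le p^+\Big\},\tag{1}$$
where $s$ runs over the elements of $P$ with $N(s)\le N(p)/2$. Put
$$\beta(w)=\sup_{p\in P}\frac{B_w(p)}{N(p)},\qquad \beta(\lambda)=\beta(w_\lambda).$$
Thus an earlier small divisor counts as many times as its exponent fits inside a later one. Replacing the vector constraint in (1) by the corresponding constraint on total degree gives back Bruno's condition.

Call a sequence $(p_k)$ in $P$ **sparse** if the numbers $N_k=N(p_k)$ satisfy $N_1\ge2$ and $N_{k+1}\ge N_k^2$. Along such a sequence, the recursion reads
$$B_k=w_\lambda(p_k)+\max\Big\{\sum_{i<k}t_iB_i:\ t_i\ge0,\ \sum_{i<k}t_ip_i^+\le p_k^+\Big\}.\tag{2}$$

Call $p\in P$ **strong** if $w_\lambda(p)>\sqrt{N(p)}$. Say that $\lambda$ has **rank one** if any two strong indices with $N(p)\le N(p')\le N(p)^2$ are proportional, once $N(p)$ is large enough.

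Finally, call an eigenvalue $\lambda_i$ **balanced** if $-\lambda_i$ is a nonnegative real combination of the eigenvalues.

### 1.3 Results

**Theorem 1.** *Let $A$ be nonresonant, with no nontrivial Jordan block at a balanced eigenvalue. For example, $A$ may be diagonalizable.*

*(a) If $\beta(\lambda)<\infty$, then $A$ is rigid.*

*(b) If $A$ is rigid, then $\sup_kB_k/N_k<\infty$ for every sparse sequence in $P$.*

*(c) If $\lambda$ has rank one, then $A$ is rigid if and only if $\beta(\lambda)<\infty$.*

Part (b) is the main contribution. The next statement shows how much (c) covers.

**Proposition 2.** *A nonresonant $\lambda$ has rank one whenever $d-1$ of its entries form a Diophantine vector. The nonresonant vectors that do not have rank one form a set of Hausdorff dimension at most $d-2$ in $\mathbb R^d$, and at most $2d-4$ in $\mathbb C^d$ (for $d\ge2$).*

By comparison, Bruno's condition fails on a subset of $\mathbb R^d$ of dimension $d-1$.

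**Theorem 3 (maps).** *Let $A$ be invertible and diagonalizable, with distinct eigenvalues $\mu_j=e^{2\pi i\lambda_j}$, where $1\le\operatorname{Re}\lambda_j<2$. Assume $\mu^\alpha\ne\mu_j$ for $|\alpha|\ge2$. Then $\lambda'=(-1,\lambda)$ is nonresonant, and:*

*(a) If $\beta(\lambda')<\infty$, then every germ of map $Az+O(|z|^2)$ is holomorphically linearizable.*

*(b) If every such germ is holomorphically linearizable, then $\operatorname{diag}(\lambda')$ is rigid.*

*Hence $\beta(\lambda')<\infty$ is necessary and sufficient when $\lambda'$ has rank one.*

**Theorem 4.** *Let $\ell_k$ be positive integers with $\ell_{k+1}\ge3\ell_k$. Put $Q_k=(3+2\sqrt2)^{\ell_k}$ and $\xi=\sum_k1/Q_k$. Then both matrices below are nonresonant, and*
$$\operatorname{diag}(-1,\sqrt2,\xi)\text{ is rigid}\iff\sup_k\frac{\log Q_{k+1}}{Q_k}<\infty,$$
$$\operatorname{diag}(-1,\sqrt2,-\xi)\text{ is rigid}\iff\sum_k\frac{\log Q_{k+1}}{Q_k}<\infty.$$
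*The same criteria hold, respectively, for maps of $\mathbb C^2$ with multipliers $(e^{2\pi i\sqrt2},e^{\pm2\pi i\xi})$.*

For both signs, Bruno's condition is the convergence of the series. Taking $\ell_{k+1}=\lceil Q_k\rceil$ gives a rigid matrix that violates Bruno's condition, and even has $\limsup2^{-k}\Omega_k>0$.

The Jordan blocks excluded from Theorem 1 have a simple description, with or without resonances. Gong's nilpotent phenomenon is the only rigid case.

**Theorem 5.** *If a balanced eigenvalue of $A$ carries a nontrivial Jordan block, then $A$ is rigid if and only if $A$ is nilpotent.*

We include Theorem 5 for completeness. Its ingredients are known: see [SV] for convergence, and [I, Y, GY] for divergence caused by Jordan blocks.

Two cases remain open here. I do not prove that $\beta(\lambda)<\infty$ is necessary when $\lambda$ fails to have rank one. Nor do I treat resonant matrices beyond Theorem 5.

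The proof of necessity follows Yoccoz's strategy [Y] of reversing a renormalization by gluing. The new device is to treat a nearly resonant monomial as an independent variable. The gluing then takes place in one complex variable, with coefficients in a Banach algebra, and reduces to two contraction arguments. The proof of sufficiency uses Siegel's majorants with a counting lemma that keeps track of directions. The idea of losing domain only in the direction of each small divisor also appears in [AC].

## 2. Arithmetic

**Lemma 6.**

*(a) The functional $\beta$ is monotone, positively homogeneous and subadditive in $w$.*

*(b) $\beta(w)\le\sum_{k\ge0}2^{-k}\max\{w(p):2^k\le N(p)<2^{k+1}\}$.*

*(c) If $w$ vanishes outside $S\subset P$, then both (1) and the supremum defining $\beta(w)$ may be restricted to $S$.*

*(d) Suppose a sparse sequence satisfies $p_k^+/N_k\ge e^{-\varepsilon_k}p_{k-1}^+/N_{k-1}$, with $\varepsilon_k\ge0$ summable. Then $\sup B_k/N_k<\infty$ if and only if $\sum w_\lambda(p_k)/N_k<\infty$.*

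*Proof.* Part (a) holds for each $B_w(p)$, by induction on $N(p)$. Part (b) follows from
$$\frac{B_w(p)}{N(p)}\le\frac{w(p)}{N(p)}+\max_{N(s)\le N(p)/2}\frac{B_w(s)}{N(s)}.$$
For (c), repeatedly replace each $s\notin S$ by an optimal combination in the definition of $B_w(s)$.

For (d), we always have $B_k/N_k\le\sum_{i\le k}w_\lambda(p_i)/N_i$. Using only $i=k-1$ in (2) gives
$$B_k/N_k\ge w_\lambda(p_k)/N_k+e^{-\varepsilon_k}B_{k-1}/N_{k-1}.\qquad\square$$

By (a) and (b), finiteness of $\beta$ is unaffected if we discard the indices that are not strong, or finitely many indices.

**Lemma 7.** *Suppose $\lambda$ has rank one. Apart from finitely many, the primitive strong indices form a sparse sequence, possibly finite or empty. If $\sup B_k/N_k<\infty$ for this sequence, then $\beta(\lambda)<\infty$.*

*Proof.* Since $\delta(mp)=m\delta(p)$, the strong indices on a ray form a finite initial segment $p,2p,\dots,m_0p$, with $p$ primitive. Discard finitely many rays and list the remaining primitive vectors $p_k$ by size. Apply the rank-one condition successively to $p_k,2p_k,\dots$. It gives $N_{k+1}>N(mp_k)^2$ for every strong multiple $mp_k$. In particular the sequence is sparse.

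Let $w$ be the restriction of $w_\lambda$ to the remaining strong indices. Write $w_k=w(p_k)$ and $h_k=B_k-w_k$. We prove by induction that
$$B_w(mp_k)\le2mh_k+(2m-1)w_k\le2mB_k.\tag{3}$$
By Lemma 6(c), an optimal combination for $mp_k$ uses only multiples of earlier $p_j$ and vectors $m_ip_k$ with $m_i\le m/2$. Let the latter have coefficients $t_i$, and put $y=\sum t_im_i\le m$. Then $\sum t_i\ge2y/m$.

The earlier indices fit inside $(m-y)p_k^+$, so they contribute at most $2(m-y)h_k$. Since $w(mp_k)\le w_k$, we obtain
$$B_w(mp_k)\le w_k+2mh_k+\Big(2y-\sum t_i\Big)w_k\le2mh_k+(2m-1)w_k.$$
This proves (3), and the lemma follows. $\square$

Thus Theorem 1(c) follows from parts (a) and (b).

For $\lambda=(-1,\theta)$ with $\theta>0$ irrational, the directions of the $p_k$ converge at rate $O(1/N_k)$ to that of $(\theta,1)$. Lemma 6(d) then identifies our condition with Bruno's. So we also recover the necessity of Bruno's condition in the settings of [Y, PY].

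*Proof of Proposition 2.* Let $p,p'$ be strong, with $N=N(p)\le N(p')\le N^2$.

Suppose $(\lambda_1,\dots,\lambda_{d-1})$ is Diophantine, meaning that $|\delta(k)|\ge c|k|^{-\tau}$ for all nonzero $k\in\mathbb Z^{d-1}\times\{0\}$. The vector $k=p'_dp-p_dp'$ lies in this lattice. It satisfies $|k|=O(N^3)$ and $|\delta(k)|=O(N^2e^{-\sqrt N})$. For large $N$ this forces $k=0$, and the same inequality forces $p_d\neq0$. So $p$ and $p'$ are proportional.

In general, if $p,p'$ are independent, their Gram determinant is at least $1$. Then $\lambda$ lies within $N^Ce^{-\sqrt N}$ of the codimension-two subspace they annihilate. For each $N$ there are at most $N^C$ such subspaces. A vector not of rank one belongs to these neighbourhoods for infinitely many $N$. Covering their bounded parts by balls of radius $N^Ce^{-\sqrt N}$ gives the dimension bounds. $\square$

## 3. Sufficiency

**Lemma 8.** *Let $\mathcal T$ be a finite rooted forest with labels $\alpha_v\in\mathbb N^d$, $|\alpha_v|\ge2$. Assume that the labels of the children of $v$ have sum at most $\alpha_v$, and that none of them equals $\alpha_v$. Then, for each $j$,*
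$$\sum_vw_\lambda(\alpha_v-e_j)\le2\,\#\mathcal T+12\,\beta(\lambda)\sum_{v\ \mathrm{root}}|\alpha_v|.$$

*Proof.* For $i\ge1$, let $V_i$ be the set of vertices with $w_\lambda(\alpha_v-e_j)\ge2^i$. The left side is at most $2\,\#\mathcal T+\sum_i2^i\,\#V_i$.

Regard $V_i$ as a forest under the ancestor relation. Let $V_i^0$ and $V_i^1$ consist of its vertices with no child and with one child, respectively. Then $\#V_i\le2\,\#V_i^0+\#V_i^1$. Define
$$p_{v,i}=\begin{cases}\alpha_v-e_j,&v\in V_i^0,\\ \alpha_v-\alpha_c,&v\in V_i^1\text{ with child }c\in V_i.\end{cases}$$
In both cases $p_{v,i}\in P$ and $|\delta(p_{v,i})|\le2e^{-2^i}$. Hence $w_\lambda(p_{v,i})\ge2^{i-1}$.

Represent each $\alpha_v$ by a set $S_v$ containing $(\alpha_v)_l$ points of colour $l$. Choose these sets so that different roots have disjoint sets, and the children of $v$ have disjoint subsets of $S_v$. For $v\in V_i$, let $S_{v,i}$ be $S_v$ minus the sets of its children in $V_i$.

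For fixed $i$, the sets $S_{v,i}$ are disjoint. For $i<i'$, the set $S_{v,i}$ is either contained in or disjoint from $S_{v',i'}$, because $V_{i'}\subset V_i$.

Fix $\kappa\in\{0,1\}$. The pairs $(v,i)$ with $v\in V_i^\kappa$ form a new forest, in which $(v,i)$ lies below $(v',i')$ when $i<i'$ and $S_{v,i}\subset S_{v',i'}$. Incomparable pairs have disjoint sets. Consequently the vectors $p^+$ of the children of a pair have sum at most the vector $p^+$ of that pair. For $\kappa=0$ this uses $\sum(a_c-1)^+\le(\sum a_c-1)^+$.

We claim that the sum of $2^{i-1}$ over the subtree rooted at a pair with label $p$ is at most $2B_{w_\lambda}(p)$. The pairs in this subtree with $N>N(p)/2$ form a chain. They have distinct values of $i$, so they contribute at most $2w_\lambda(p)$. The other pairs form subtrees whose root labels are admissible in (1), each with coefficient $1$. The claim follows by induction.

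Summing over the roots of the new forest gives
$$\sum_i2^i\,\#V_i^\kappa\le4\beta(\lambda)\sum_{v\ \mathrm{root\ of}\ \mathcal T}|\alpha_v|.$$
This proves the lemma. $\square$

*Proof of Theorem 1(a).* Grade polynomials by their multidegree $\alpha\in\mathbb N^d$ with respect to the generalized eigenspaces of $A$. Use the $\ell^1$ norm of the coefficients in a Jordan basis. The formal conjugacy $h=\mathrm{id}+\cdots$ from $Az$ to $Az+f$ satisfies
$$\mathcal Lh:=Dh\cdot Az-Ah=f\circ h.$$
We first show that, in multidegree $\alpha$ with $|\alpha|\ge2$,
$$\|\mathcal L_\alpha^{-1}\|\le C\exp\Big(C\sum_jw_\lambda(\alpha-e_j)\Big).\tag{4}$$

The eigenvalues generate a polyhedral cone in $\mathbb C$, and the balanced ones are those in its largest linear subspace. So some real linear form vanishes on the balanced eigenvalues and is positive on the others. If $m$ is the degree of $\alpha$ in the unbalanced variables, it follows that $|\delta(\alpha-e_j)|\ge cm-C$ for some $c>0$.

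Scale the Jordan basis so that the off-diagonal entries are at most $c/2$. On maps with values in the $j$th generalized eigenspace,
$$\mathcal L_\alpha=\delta(\alpha-e_j)+\mathcal N,\qquad\|\mathcal N\|\le\tfrac c2(m+1),\qquad\mathcal N^{n(m+1)}=0.$$
For large $m$, the inverse has norm at most $1$. For bounded $m$, the Neumann series has bounded length. This proves (4).

Since $f$ is holomorphic,
$$\|h_\alpha\|\le\|\mathcal L_\alpha^{-1}\|\sum_{l\ge2}C^l\sum_{\alpha_1+\dots+\alpha_l=\alpha}\ \prod_{i=1}^l\|h_{\alpha_i}\|.$$
Iterating bounds $\|h_\alpha\|$ by a sum over plane rooted trees with $|\alpha|$ coloured leaves, in which every internal vertex has at least two children. Each tree has fewer than $2|\alpha|$ vertices, so there are at most $C^{|\alpha|}$ trees.

A tree contributes at most $C^{|\alpha|}\prod_v\|\mathcal L_{\alpha_v}^{-1}\|$, where $v$ runs over its internal vertices. By (4) and Lemma 8, this is at most $C_1^{|\alpha|}$. Hence $h$ converges. $\square$

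## 4. Enlarging the domain of a perturbation

This section contains the main construction. It uses one small divisor to conjugate any sufficiently small perturbation to a perturbation defined on a larger domain.

### 4.1 Setting

Let $\Lambda=\sum\lambda_iz_i\partial_{z_i}$ on $\mathbb C^d$ be nonresonant. Let $E=\sum z_i\partial_{z_i}$, and let $\Delta(r)$ be the polydisc of radius $r$.

An index $p\in P$ is either nonnegative or has exactly one entry $-1$, which we take to be the last. We treat the two types in parallel.

* **Type I** ($p\ge0$). Put $z=(z_1,\dots,z_d)$, $\nu=0$, and $X_g=\Lambda+g(z)E$.
* **Type II** ($p_d=-1$). Put $z=(z_1,\dots,z_{d-1})$, $x=z_d$, $\nu=\lambda_d$, and $X_g=\Lambda+g(z,x)\partial_x$.

In both cases $q=p^+$ is a multi-index for $z$, and $\Lambda z^q=(\nu+\delta(p))z^q$.

A **gauge** is a function on the nonnegative orthant of the form
$$H(\alpha)=\max\Big\{\sum t_iB_i:\ t_i\ge0,\ \sum t_iq_i\le\alpha\Big\},$$
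given by finitely many nonzero $q_i\ge0$ and numbers $B_i\ge0$. A gauge is nonnegative, monotone and superadditive.

For an open set $U$ in some auxiliary variables, let $\mathcal A(H,\rho;U)$ consist of the series $f=\sum_{|\alpha|\ge2}f_\alpha z^\alpha$, with $f_\alpha$ holomorphic on $U$, such that
$$\|f\|=\sum_\alpha\sup_U|f_\alpha|\ \rho^{|\alpha|}e^{-H(\alpha)}<\infty.$$
By superadditivity, this is a commutative Banach algebra, without unit. Write $\mathcal G(H,\rho,\sigma)$ for this algebra with no auxiliary variable in type I, and with $U=\{|x|<\sigma\}$ in type II.

We will use the following fact twice.

**Fixed point principle.** *In a commutative Banach algebra, let $F(s)=\sum_{j\ge0}F_js^j$ with $\|F_j\|\le\varepsilon\kappa^{-j}$. Let $J$ be a linear operator with $\|J\|\varepsilon\le\kappa/8$. Then $b=JF(b)$ has a solution with $\|b\|\le2\|J\|\varepsilon$.*

Indeed, on the ball $\|b\|\le\kappa/2$, the map $F$ is bounded by $2\varepsilon$ and has Lipschitz constant at most $4\varepsilon/\kappa$.

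### 4.2 The extension

**Proposition 9.** *For each $M>0$ there is $N_0=N_0(\lambda,M)$ with the following property. Let $p\in P$, $q=p^+$, $N=|q|\ge N_0$ and $\delta=\delta(p)$, with $|\delta|\le1$. Given a gauge $H$, set*
$$\eta=N^{-1/2},\qquad R=|\delta|^{-1/2},\qquad B=H(q)+\log R,$$
$$H'(\alpha)=\max\{H(\alpha-tq)+tB:\ t\ge0,\ tq\le\alpha\}.$$
*Assume that $0<r\le1\le\rho$, $\ \rho/r\le e^M$, $\ 1\le\sigma\le N$, and*
$$H'(\alpha)\le|\alpha|\log(\rho/r)\quad\text{for all }\alpha.\tag{5}$$
*Let $G\in\mathcal G(H',\rho e^\eta,50\sigma)$ satisfy $\|G\|\le e^{-N^2}$. Then there are*

* *$g\in\mathcal G(H,\rho,\sigma)$ with $\|g\|\le2|\delta|^{1/2}$, and*
* *a holomorphic map $\Psi:\Delta(re^{-\eta})\to\Delta(r)$, tangent to the identity at $0$,*

*such that $\Psi^*X_g=X_G$ near $0$.*

*Proof.* Put $c=e^B\rho^{-N}$. The monomial $cz^q$ has norm $R$ in $\mathcal G(H,\rho,\sigma)$. By (5),
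$$cr^N\le1,\qquad R\le e^B\le e^{MN}.$$
Call an element **negligible** if its norm is at most $e^{-N^2+CN}$, with $C$ depending only on $\lambda$ and $M$. Multiplication by a fixed power of $R$, $e^B$, $1/|\delta|$ or $N$ preserves negligibility.

Write $\mathcal A_j(U)=\mathcal A(H,\rho e^{j\eta/4};U)$ for $0\le j\le4$. Two operations map $\mathcal A_j$ to $\mathcal A_{j-1}$:

* the substitution $z\mapsto\theta z$, where $\theta$ is holomorphic on $U$ and $|\theta|\le e^{C/N}$, has norm at most $1$ for large $N$;
* each $z_i\partial_{z_i}$ has norm at most $4/\eta$.

By (5), the norms of these algebras dominate the supremum on $\Delta(r)\times U$. Identities between series can therefore be checked pointwise near $z=0$.

**Step 1: make the monomial an independent variable.** For each $\alpha$ with $|\alpha|\ge2$, choose $t$ attaining $H'(\alpha)$. Put
$$m=\max(0,\lfloor t\rfloor-1),\qquad\alpha'=\alpha-mq.$$
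Then $|\alpha'|\ge2$ and $H(\alpha')+mB\ge H'(\alpha)-2B$.

Replace $z^\alpha$ in $G$ by $z^{\alpha'}(u/c)^m$, where $u$ is a new variable. In $\mathcal A_4(\{|u|<e^{\sqrt N}\})$, this monomial has norm
$$(\rho e^\eta)^{|\alpha|}e^{-H(\alpha')-mB}\le e^{2B}(\rho e^\eta)^{|\alpha|}e^{-H'(\alpha)}.$$
Call the resulting series $\widetilde G$, after multiplying it by $N$ in type I. It is negligible in $\mathcal A_4$ on $|u|<e^{\sqrt N}$, with $|x|<50\sigma$ in type II.

On the enlarged space define
$$L=\Lambda+(\nu+\delta)u\partial_u,\qquad W=\begin{cases}E/N+u\partial_u&\text{(type I)},\\ \partial_x&\text{(type II)}.\end{cases}$$
Both fields are tangent to $\Sigma=\{u=cz^q\}$, which we identify with the original space. The restriction of $L+\widetilde GW$ to $\Sigma$ is $X_G$.

Let $T^s$ be the flow of $W$. It is $(e^{s/N}z,e^su)$ in type I and $(z,u,x+s)$ in type II. For a function $a$, put $T_a(\zeta)=T^{a(\zeta)}(\zeta)$. Such maps preserve $\Sigma$, and direct calculation gives
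$$T_a\circ T_b=T_{b+a\circ T_b},\qquad T_a^*(L+fW)=L+\frac{f\circ T_a-(L-\nu)a}{1+Wa}\,W.\tag{6}$$

Our model field is
$$Y=L+\delta uW.$$
By (6), $Y=\Phi^*L$, where
$$\Phi=\begin{cases}T_{-\log(1+u)}:(z,u)\mapsto\big(z(1+u)^{-1/N},\,u/(1+u)\big)&\text{(type I)},\\ T_{-u}:(z,u,x)\mapsto(z,u,x-u)&\text{(type II)}.\end{cases}\tag{7}$$

**Step 2: remove the perturbation in a logarithmic chart.** We solve
$$(L-\nu)\gamma=\widetilde G\circ T_\gamma.\tag{8}$$
By (6), this says that $T_\gamma^*(L+\widetilde GW)=L$.

In type I, substitute $u=e^\tau$ and work in $\mathcal A_3(\{|\tau|<8\})$.

In type II, substitute $x=-ue^\tau$ with $|\tau|<1$. Expand in powers of $u$ as well as $z$, and use the norm
$$\sum_{\alpha,m}\sup_\tau|f_{\alpha,m}|\,(9\sigma)^m(\rho e^{3\eta/4})^{|\alpha|}e^{-H(\alpha)}.$$

In both cases, Cauchy's inequalities show that $F(s)=\widetilde G\circ T^s$ satisfies the hypothesis of the fixed point principle with $\kappa=1$ and negligible $\varepsilon$. In type II, this uses $|-ue^\tau+s|<50\sigma$ for $|u|<18\sigma$ and $|s|<1$.

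On each coefficient, $L-\nu$ acts as $\pm\delta(\partial_\tau+\omega)$ for some $\omega\in\mathbb C$. Let $\tau_0$ minimize $\operatorname{Re}(\omega\tau)$ on the closed $\tau$-disc. Integration along segments gives a right inverse of $\partial_\tau+\omega$:
$$f\longmapsto\int_{\tau_0}^\tau e^{-\omega(\tau-\zeta)}f(\zeta)\,d\zeta.$$
The exponential has modulus at most $1$ on the segment. So this inverse has norm at most $16$, **uniformly in $\omega$**.

Thus $L-\nu$ has a right inverse of norm at most $16/|\delta|$, whatever the other small divisors are. The fixed point principle gives a negligible solution $\gamma$ of (8).

**Step 3: glue the perturbed field to the model.** In type I, put
$$U_+=\{|u|<3R,\ \operatorname{Re}u>-\tfrac23\},\qquad U_-=\{|u|<3R,\ \operatorname{Re}u<-\tfrac13\},$$
$$V=\{|u|<4R,\ \operatorname{Re}u>-\tfrac34\},\qquad S=V\cap\{\operatorname{Re}u<-\tfrac14\}.$$
In type II, put
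$$U_+=\{|u|<9\sigma,\ |x|<2\sigma\},\qquad U_-=\{6\sigma<|u|<10\sigma+3R,\ |x|<2\sigma\},$$
$$V=\{|u|<9\sigma,\ |x|<3\sigma\},\qquad S=V\cap\{|u|>6\sigma\}.$$
For $|s|<\kappa:=1/(100R)$, the action of $T^s$ on the auxiliary variables sends $U_+$ into $V$ and $U_+\cap U_-$ into $S$.

On $V$, define
$$Y_+=\Phi^*(L+\widetilde GW)=Y+G_+W.$$
Here $G_+=(1+u)\,\widetilde G\circ\Phi$ in type I, and $G_+=\widetilde G\circ\Phi$ in type II. This function is negligible in $\mathcal A_3(V)$. In type I, we use that $|1+u|\ge1/4$ and $|u/(1+u)|\le3$ on $V$.

Over $S$, the map $\Phi$ lifts to the chart of Step 2:

* In type I, $u/(1+u)$ has modulus between $1/3$ and $3$ and is never a positive real. Its logarithm with imaginary part in $(0,2\pi)$ lies in $\{|\tau|<8\}$.
* In type II, $|x/u|<1/2$, so $\tau=\log(1-x/u)$ lies in $\{|\tau|<1\}$.

Hence $\Phi^{-1}\circ T_\gamma\circ\Phi=T_{\gamma'}$ over $S$, where
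$$\gamma'=\begin{cases}\gamma\circ\Phi-\log\big(1-u(e^{\gamma\circ\Phi}-1)\big)&\text{(type I)},\\ \gamma\circ\Phi&\text{(type II)}.\end{cases}$$
The function $\gamma'$ is negligible in $\mathcal A_2(S)$, and
$$T_{\gamma'}^*Y_+=Y.\tag{9}$$

Every bounded holomorphic function $f$ on $U_+\cap U_-$ splits as $f_+-f_-$, with $f_\pm$ holomorphic on $U_\pm$. To see this, take a smooth cutoff $\chi$ that is $0$ near $U_+\setminus U_-$ and $1$ near $U_-\setminus U_+$. It can be chosen as a function of $\operatorname{Re}u$ in type I and of $|u|$ in type II, with gradient bounded by an absolute constant. Put
$$k=\frac1{\pi u}*\big(f\,\partial_{\bar u}\chi\big),\qquad f_+=\chi f-k,\qquad f_-=(\chi-1)f-k,$$
where the convolution is in the $u$-plane and $f$ is extended by zero. The linear operators $f\mapsto f_\pm$ have norm $O(R+\sigma)$ for the supremum norms. Applied coefficientwise, they act on $\mathcal A_1$ with the same bound.

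Apply the fixed point principle in $\mathcal A_1(U_+\cap U_-)$, with $F(s)=\gamma'\circ T^s$, to solve
$$b=(\gamma'\circ T_b)_-.$$
The right side extends $b$ to $U_-$. Define $a=(\gamma'\circ T_b)_+$ on $U_+$. Both functions are negligible, and $a=b+\gamma'\circ T_b$ on the overlap. By (6), this means $T_a=T_{\gamma'}\circ T_b$.

By (9), the fields $T_a^*Y_+$ over $U_+$ and $T_b^*Y$ over $U_-$ agree on the overlap. They define a single field $Y+\tilde gW$. Formula (6) and Cauchy's estimates show that $\tilde g$ is negligible in $\mathcal A_0$ on $|u|<2R$, with $|x|<\sigma$ in type II. Here we use that every point of this region is the centre of a disc or bidisc of radius $1/6$ contained in $U_+$ or in $U_-$.

**Step 4: restrict to $\Sigma$.** The restriction of $Y+\tilde gW$ to $\Sigma$ is $X_g$, where
$$g=\delta cz^q+\tilde g|_{u=cz^q},$$
divided by $N$ in type I. Since $\|cz^q\|=R$, expansion in powers of $u$ gives
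$$\|g\|\le|\delta|R+2\|\tilde g\|\le2|\delta|^{1/2}.$$

The map $\Theta=(\Phi\circ T_a)|_\Sigma$ is tangent to the identity and satisfies $\Theta^*X_G=X_g$. On $\Delta(re^{-\eta/2})$ we have $|cz^q|\le e^{-\sqrt N/2}$. So $\Theta$ is holomorphic there, and $\Theta-\mathrm{id}=O(e^{-\sqrt N/2})$.

Since $r\ge e^{-M}$, this error is $o(r\eta)$ as $N\to\infty$. Cauchy's estimates and the contraction principle give a holomorphic inverse $\Psi$ of $\Theta$ on $\Delta(re^{-\eta})$, with values in $\Delta(r)$. $\square$

## 5. Necessity

For a nonresonant field $X=Az+f$, let $\varphi_X$ be the unique formal map tangent to the identity with $\varphi_X^*(Az)=X$. The following use of polynomial dependence on $f$ goes back to Ilyashenko [I] and Pérez-Marco [PM].

**Lemma 10.** *Let $A$ be nonresonant and rigid. There is $r_0\in(0,1)$ with the following property. If $f=O(|z|^2)$ is holomorphic on $\Delta(1)$, with components bounded by $1$, then $\varphi_{Az+f}$ converges on $\Delta(r_0)$ and maps it into $\Delta(1)$. The analogous statement holds for maps.*

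*Proof.* Each coefficient $\varphi_\alpha(f)$ is a polynomial of degree less than $|\alpha|$ in finitely many Taylor coefficients of $f$. The closed sets
$$\{f:\ |\varphi_\alpha(f)|\le K^{|\alpha|}\text{ for all }\alpha\},\qquad K\in\mathbb N,$$
cover the Banach space of bounded holomorphic $f=O(|z|^2)$ on $\Delta(1)$. By Baire's theorem, one of them contains a ball, say with centre $f_0$.

When a disc is dilated by a factor $t\ge1$, the supremum of a polynomial of degree $m$ grows by at most $t^m$. Apply this on complex lines through $f_0$. It gives $|\varphi_\alpha(f)|\le K_1^{|\alpha|}$ throughout the unit ball, which proves the lemma. $\square$

*Proof of Theorem 1(b).*

**Reduction to the diagonal case.** Choose one eigen-covector for each $\lambda_i$. Together they define a surjection $\pi:\mathbb C^n\to\mathbb C^d$ with $\pi A=\operatorname{diag}(\lambda)\pi$. Let $\iota$ be a linear right inverse of $\pi$.

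A field $X=\Lambda+f$ lifts to $\widetilde X=Az+\iota f(\pi z)$. Both $\pi\circ\varphi_{\widetilde X}$ and $\varphi_X\circ\pi$ solve $\widetilde X\psi=\operatorname{diag}(\lambda)\psi$ with linear part $\pi$. By nonresonance they are equal. So $\varphi_X$ converges, and $\operatorname{diag}(\lambda)$ is rigid. Let $r_0$ be its constant from Lemma 10, and put $M=2+\log(1/r_0)$.

**Reduction of the sequence.** By Lemma 6, we may split the sequence into finitely many subsequences. We may also discard finitely many terms, and all terms that are not strong. So we may assume that:

* all $p_k$ are strong;
* all are of type I, or all are of type II with the same negative entry;
* $N_{k+1}\ge N_k^8$, and $N_1$ is as large as we wish.

By homogeneity, we may compute the numbers $B_k$ in (2) with the weights $w_\lambda(p_k)/2$. Let $H_k$ be the gauge defined by $(p_i^+,B_i)_{i\le k}$, with $H_0=0$. Then $H_k$ is obtained from $H_{k-1}$ exactly as $H'$ is obtained from $H$ in Proposition 9. Set
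$$\rho_k=\exp\sum_{i\le k}N_i^{-1/2},\qquad r_k=r_0/\rho_k,\qquad\sigma_k=50^k,\qquad\varepsilon_0=1,\qquad\varepsilon_k=e^{-N_k^2}.$$
For $N_1$ large, we have $\rho_k/r_k\le e^M$, $\ \sigma_{k-1}\le N_k$, and $2|\delta(p_k)|^{1/2}\le\varepsilon_{k-1}$.

**Induction.** We prove the following two statements for every $k$.

* $(\mathrm A_k)$: $H_k(\alpha)\le|\alpha|\log(\rho_k/r_k)$ for all $\alpha$.
* $(\mathrm B_k)$: If $g\in\mathcal G(H_k,\rho_k,\sigma_k)$ and $\|g\|\le\varepsilon_k$, then $\varphi_{X_g}$ converges on $\Delta(r_k)$ and maps it into $\Delta(1)$.

For $k=0$, the first is trivial and the second follows from Lemma 10. Assume both hold for $k-1$. Write $q=p_k^+$, $N=N_k$ and $c=e^{B_k}\rho_{k-1}^{-N}$.

First apply $(\mathrm B_{k-1})$ to the model $Y|_\Sigma$, whose perturbation has norm at most $|\delta(p_k)|^{1/2}$. By (7), its linearization is
$$z(1+cz^q)^{-1/N}\quad\text{(type I)},\qquad(z,\,x-cz^q)\quad\text{(type II)}.$$
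Holomorphy on $\Delta(r_{k-1})$ in type I, or Cauchy's inequality in type II, forces $c\,r_{k-1}^N\le1$. That is,
$$B_k\le N_k\log(\rho_{k-1}/r_{k-1}).\tag{10}$$
Together with $(\mathrm A_{k-1})$, this proves (5) for $\rho=\rho_{k-1}$ and $r=r_{k-1}$. In particular $(\mathrm A_k)$ holds.

Now let $G\in\mathcal G(H_k,\rho_k,\sigma_k)$ have norm at most $\varepsilon_k$. Proposition 9 provides a function $g$ to which $(\mathrm B_{k-1})$ applies, and a conjugacy $\Psi:\Delta(r_k)\to\Delta(r_{k-1})$. By uniqueness, $\varphi_{X_G}=\varphi_{X_g}\circ\Psi$. This proves $(\mathrm B_k)$.

Finally, (10) gives $B_k/N_k\le M$ for all $k$. This completes the proof of Theorem 1. $\square$

## 6. Maps: proof of Theorem 3

A resonance of $\lambda'$ would be a relation $-m+\langle\alpha,\lambda\rangle\in\{-1,\lambda_1,\dots,\lambda_d\}$ with $m+|\alpha|\ge2$. If the value is $-1$, then $\alpha\ne0$ and $\mu^\alpha=1$, which is excluded. If the value is $\lambda_j$, comparing real parts forces $|\alpha|\ge2$, and then $\mu^\alpha=\mu_j$ is excluded too. So $\lambda'$ is nonresonant.

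**(a)** The equation $h\circ A-Ah=f\circ h$ has the same tree majorant as in §3. Its divisors satisfy
$$|\mu^\alpha-\mu_j|\ge c\min\big(1,\operatorname{dist}(\langle\alpha,\lambda\rangle-\lambda_j,\mathbb Z)\big).$$
Fix a tree with root label $\alpha$, and fix $j$. Keep only the internal vertices where this distance is less than $1/4$; the others contribute at most $C^{|\alpha|}$. Let $m_v$ be the nearest integer at such a vertex. Then $0\le m_v\le2|\alpha_v|$.

If $v$ has $l\ge1$ children in the resulting forest, then
$$m_v-\sum_cm_c\ge(l-1)\operatorname{Re}\lambda_j-\frac{l+1}4>-1.$$
So this integer is nonnegative. The labels $(m_v,\alpha_v)$ therefore satisfy the hypotheses of Lemma 8 for $\lambda'$, and the roots have total size at most $3|\alpha|$. Convergence follows as in §3.

**(b)** Taking products with linear maps reduces us to $A=\operatorname{diag}(\mu)$. Apply Lemma 10 to $f=z^\alpha e_j$. It gives
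$$|\mu^\alpha-\mu_j|\ge C^{-|\alpha|}\qquad(|\alpha|\ge2).\tag{11}$$

Let $X$ have linear part $\Lambda'=-t\partial_t+\sum\lambda_jz_j\partial_{z_j}$. We use two classical facts; see [IY, §§7, 16]. The stable and unstable manifolds of a hyperbolic holomorphic singularity are holomorphic. Formal power series solutions of a linear system $ty'=M(t)y+b(t)$ converge on any disc about $0$ on which $M$ and $b$ are holomorphic.

Straighten the two invariant manifolds to $\{z=0\}$ and $\{t=0\}$. Then $X=UZ$, where $U(0)=1$ and the field $Z$ satisfies $Zt=-t$.

The formal linearization of $Z$ has the form $(t,\psi(t,z))$, with $\psi(t,0)=0$ and $Z\psi=\operatorname{diag}(\lambda)\psi$. The homogeneous parts of $\psi$ in $z$ successively solve linear systems of the above form. So they are all holomorphic on one fixed $t$-disc.

For small $\varepsilon>0$, let $F$ be the time-$2\pi i$ map of $Z$ on $\{t=\varepsilon\}$. As formal series in $z$,
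$$\psi(\varepsilon,F(z))=A\,\psi(\varepsilon,z).$$
Thus $DF(0)$ is conjugate to $A$, and $\psi(\varepsilon,\cdot)$ formally linearizes $F$. A formal linearization is determined by its linear part, so our hypothesis implies that $\psi(\varepsilon,\cdot)$ converges.

Transport by the flow shows that $\psi$ converges and is bounded for $|t|=\varepsilon$ and $|z|<r$, for some $r>0$. The maximum principle, applied to each coefficient in $z$, extends the convergence to $|t|\le\varepsilon$. So we may assume $X=U\Lambda'$.

By (11), the equation $\Lambda'b=1/U-1$ has a convergent solution with $b(0)=0$. The map $\zeta\mapsto\exp(b(\zeta)\Lambda')\zeta$ linearizes $X$. $\square$

## 7. The examples: proof of Theorem 4

Write $\sum_{i\le k}1/Q_i=m_k-n_k\sqrt2$. Here $m_k$ and $n_k$ are positive integers comparable to $Q_k$. For $\lambda=(-1,\sqrt2,\pm\xi)$, put $p_k=(m_k,n_k,\pm1)$, with the same sign. Then
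$$N_k\asymp Q_k,\qquad\delta(p_k)=\sum_{i>k}1/Q_i\asymp1/Q_{k+1}.$$

We first identify the strong indices. Let $p\in\mathbb Z^3$ be large, and choose $k$ with $Q_k\le|p|^4<Q_{k+1}$. Choose the integer $l$ so that $p-lp_k$ has last entry zero. If $p\ne lp_k$, Liouville's inequality for $\sqrt2$ gives
$$|\delta(p-lp_k)|\ge\frac c{|p|Q_k},\qquad\text{whereas}\qquad|l\,\delta(p_k)|\le\frac{C|p|}{Q_{k+1}}.$$
Since $|p|^2Q_k\le Q_{k+1}^{5/6}$, the first quantity dominates. Hence $|\delta(p)|\ge c'|p|^{-5}$.

It follows that $\lambda$ is nonresonant, and that all but finitely many strong indices are multiples of the $p_k$. It also follows that Bruno's condition is equivalent to $\sum Q_k^{-1}\log Q_{k+1}<\infty$. By Proposition 2, $\lambda$ has rank one. By Theorem 1 and Lemmas 6 and 7, rigidity is equivalent to $\sup B_k/N_k<\infty$ for the sequence $(p_k)$.

For the sign $+$, the last coordinate in (2) imposes $\sum t_i\le1$. Therefore
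$$w_\lambda(p_k)\le B_k\le\sum_{i\le k}w_\lambda(p_i).$$
So $B_k\asymp\log Q_{k+1}$, which gives the first criterion.

For the sign $-$, we have $p_k^+=(m_k,n_k,0)$ and $m_k/n_k=\sqrt2+O(1/Q_k)$. Lemma 6(d) gives the second criterion.

For maps, apply Theorem 3 with $\lambda'=(-1,\sqrt2,1+\xi)$ or $\lambda'=(-1,\sqrt2,2-\xi)$. The same argument applies, with $m_k$ replaced by $m_k+1$ or $m_k-2$, respectively. $\square$

## 8. Jordan blocks: proof of Theorem 5

**If $A$ is not nilpotent, it is not rigid.** Let $D$ be the field $Az$, and let $D_s$ be its semisimple part. Let $\lambda_1$ be balanced and carry a nontrivial Jordan block. Choose independent linear forms $x_1,\dots,x_d,y$ with
$$Dx_i=\lambda_ix_i,\qquad Dy=\lambda_1y+x_1.$$

There is a vector $v\ge0$ with $v_1>0$ and $\langle v,\lambda\rangle=0$. Also, some $\lambda_l$ is nonzero. Fix a large integer $m$, and consider the multi-indices $\alpha=\lfloor tv\rfloor+me_l$ for large $t$. They form an infinite set on which
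$$1\le|\langle\alpha,\lambda\rangle|\le C,\qquad\alpha_1\ge c|\alpha|.$$
Summing over this set, put $g=\sum y^{\alpha_1}x_2^{\alpha_2}\cdots x_d^{\alpha_d}$. This series converges.

The equation $Db=g$ has a formal solution $b$ in the same multidegrees. The coefficient of $x^\alpha$ in $D_sb$ is $\pm\alpha_1!/\langle\alpha,\lambda\rangle^{\alpha_1}$, so $D_sb$ diverges.

The holomorphic field $X=D/(1+g)$ is formally linearized by $\psi(z)=e^{b(z)A}z$. Its semisimple part is therefore
$$\psi^*D_s=D_s-\frac{D_sb}{1+g}\,D,$$
which diverges. The Jordan decomposition of a formal vector field is unique, so a holomorphic linearization would make this part convergent. Hence $A$ is not rigid.

**If $A$ is nilpotent, it is rigid.** We use the $\mathfrak{sl}_2$ idea of [SV]. The matrix $A$ is the raising operator of a representation of $\mathfrak{sl}_2$ on $\mathbb C^n$. Choose an $SU(2)$-invariant Hermitian norm on $\mathbb C^n$.

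Give homogeneous vector fields the $L^2$ norm on the unit sphere. Up to sign, $\mathcal L$ is then the raising operator of a unitary representation, so its nonzero singular values are at least $1$. In degree $k$, it therefore has a right inverse on its range of norm $O(k^n)$ for the supremum norm.

Let $X=Az+f$ be formally linearizable, with $f$ of order greater than $m$. Suppose $|f|\le1$ on the ball of radius $r\in[1/2,1]$. Let $h$ be a formal conjugacy tangent to the identity, so that $\mathcal Lh=f\circ h$.

The $m$-jet $h_0$ of $h$ satisfies $\mathcal Lh_0=0$, so it preserves the field $Az$. Replacing $h$ by $h\circ h_0^{-1}$, we may assume $h=\mathrm{id}+O(|z|^{m+1})$. It follows that the $2m$-jet $f_0$ of $f$ lies in the range of $\mathcal L$.

Solve $\mathcal Lu=f_0$, with $u$ in degrees $m+1,\dots,2m$ and $|u|=O(m^{n+1})$ on the ball. Then
$$(\mathrm{id}+u)^*X=Az+(I+Du)^{-1}\big(f\circ(\mathrm{id}+u)-f_0\big),$$
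and the new remainder has order greater than $2m$.

By Schwarz's lemma, $f$, $f_0$, $u$ and $Du$ are $O(m^{n+2}e^{-\sqrt m})$ on the ball of radius $re^{-1/\sqrt m}$. For large $m$, the new remainder is therefore at most $1$ on the ball of radius $re^{-2/\sqrt m}$.

A polynomial change of variables and a dilation let us start with $r=1$ and $m$ as large as we wish. Iterate, doubling $m$ each time. The radii stay above $1/2$, and the norms of $u$ and $Du$ are summable. The compositions converge to a holomorphic linearization. $\square$
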